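\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\def\co{\colon\thinspace}
\newcommand{\Int}{\mbox{\rm Int}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\tb}{{\tt tb}}
\newcommand{\otb}{\overline{\tt tb}}
\newcommand{\xist}{\xi_{\rm st}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem*{rem}{Remark}

\begin{document}

\title{Arc index and crossing number of satellite knots}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
By a theorem of Horst Schubert, a satellite $L$ of wrapping number $m$ has
at least $m$ times as many bridges as its companion~$K$. We prove an
inequality of this kind for the arc index, $\alpha(L)>m(\alpha(K)-2)$, for
all companions outside a special class of slice knots. It follows that a
proper satellite of an alternating knot $K$ has more than $m\,c(K)$
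crossings, whatever the pattern. This settles the satellite crossing number
problem for alternating companions.
\end{abstract}

\maketitle

\section{Introduction}
The effect of satellite operations on the complexity of a knot has been
studied for a long time, e.g.\ \cite{schu54,frhe91,bime94,lack14}. For the
crossing number~$c$, even the simplest question has proved difficult:
Problem~1.67 in Kirby's list~\cite{kirb97} asks whether a satellite knot
has more crossings than its companion. In this paper we answer that question
for all satellites of alternating knots. The answer comes from a lower bound
on the arc index of a satellite, which we prove by contact topology.

Let $L$ be a link in the interior of a solid torus~$V$. Its
{\bf wrapping number} $m$ is the least number of points in which it meets a
meridional disc of~$V$. If $m\geq 1$, and $V$ is embedded in $S^3$ with a
non-trivial knot $K$ as its core, then $L$ is a {\bf satellite} with
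{\bf companion}~$K$. The satellite is {\bf proper} if it is not a core
of~$V$. The model for our results is the following theorem about the bridge
number~$b$.

\begin{thm}[Schubert]
\label{thm:Schubert}
A satellite link $L$ with companion $K$ and wrapping number $m$ satisfies
$b(L)\geq m\,b(K)$.
\end{thm}

See \cite{schu54,schu03} for proofs. These sources speak of knots, but
Schultens's argument~\cite{schu03} applies to links without change. It
simplifies the level curves of $\partial V$ by isotopies that create no new
maxima on~$L$, and then counts the maxima of $L$ above pairs of level
meridional discs. The number of components plays no part.

In Theorem~\ref{thm:arc} below we show that the arc index $\alpha$ obeys
\[ \alpha(L)>m\bigl(\alpha(K)-2\bigr), \]
unless $K$ is a slice knot such that $K$ or its mirror image has maximal
Thurston--Bennequin invariant~$-1$. The factor $m$ is optimal. From this we
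deduce in Corollary~\ref{cor:alternating} that
\[ c(L)>m\,c(K) \]
for every proper satellite knot $L$ of an alternating knot~$K$. We do not
settle Kirby's problem for arbitrary companions, nor the arc index inequality
for the slice knots just mentioned.

The best general estimate known to us is Lackenby's
$c(L)\geq 10^{-13}c(K)$, see~\cite{lack14}. Freedman and He~\cite{frhe91}
bound $c(L)$ in terms of the genus of $K$ and the winding number, which gives
no information when the winding number is zero. Ito's estimates~\cite{ito22}
depend on the braid index. For adequate companions and special patterns, such
as cables and Whitehead doubles, polynomial invariants give bounds that are
stronger than ours \cite{stoi11,kale23}. As for the arc index, the case
$m=1$ is Cromwell's formula for connected sums~\cite{crom95}, and Lee and
Takioka~\cite{leta16} have upper bounds for cables and Whitehead doubles.
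Birman and Menasco~\cite{bime94} and Nutt~\cite{nutt99} relate the arc index
of the companion to the braid index of the satellite by putting $\partial V$
into special positions. The difficulty with such an approach is that a diagram
of $L$ need not display $V$ as a tube around a diagram of~$K$,
cf.~\cite{kaza11}.

We avoid this difficulty with an idea of Ding and Geiges~\cite{dige10}. To
classify Legendrian cable links, they enclose the link in a solid torus with
convex boundary, reduce the number of dividing curves to two, and `unwind' the
solid torus by a change of longitude. This identifies it with a neighbourhood
of the zero section in $J^1(S^1)$, and statements about Legendrian links can
then be carried back and forth between $J^1(S^1)$ and~$S^3$. Here we unwind
$V$ for a positive and a negative contact structure at the same time, and we
return to $S^3$ along a {\em different} companion, namely, a torus knot. For
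that companion, Schubert's theorem gives the bound we want. Legendrian
satellites of uniformly thick companions were studied by Etnyre and
V\'ertesi~\cite{etve18}; our argument needs no assumption of that kind.

We begin with the contact geometric description of the arc index, which is due
to Dynnikov and Prasolov.

\section{Legendrian links and the arc index}
\label{section:arc}
A {\bf grid diagram} of size $n$ is a link diagram made up of $n$ horizontal
and $n$ vertical segments, with the vertical ones passing over at each
crossing. The {\bf arc index} $\alpha(L)$ is the least size of a grid diagram
for~$L$. Non-trivial knots have $\alpha\geq 5$. A grid diagram of size $n$ can
be turned into a closed braid on at most $n/2$ strands~\cite{crom95}, so
\begin{equation}
\label{eqn:bridge}
\alpha(L)\geq 2b(L).
\end{equation}

Write $L^*$ for the mirror image of an oriented link~$L$. The
Thurston--Bennequin invariant $\tb$ of a Legendrian link in $(S^3,\xist)$ is
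its linking number with its push-off transverse to~$\xist$, and $\otb(L)$
is the maximum of $\tb$ over the Legendrian realisations of~$L$. A grid
diagram of size $n$ determines Legendrian realisations of $L$ and $L^*$ whose
Thurston--Bennequin invariants add up to~$-n$, see~\cite{mats06}. By
\cite{dypr13}, both are maximal when $n$ is minimal. In other words:

\begin{thm}[Dynnikov--Prasolov]
\label{thm:DP}
Every link $L\subset S^3$ satisfies
\[ \alpha(L)=-\otb(L)-\otb(L^*).\]
\end{thm}

We want to use this formula in a form that does not involve linking numbers.
A {\bf tight pair} $(\xi_+,\xi_-)$ on an oriented $3$--manifold consists of a
positive and a negative tight contact structure. No relation between the two
is assumed. A link $L$ that is Legendrian for both structures carries two
contact framings. Let $\delta(L)$ be the number of right-handed twists of the
$\xi_-$--framing relative to the $\xi_+$--framing, summed over the components.
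This number only depends on a neighbourhood of~$L$, and it is multiplied by
$k$ when we pass to a $k$--fold covering.

On $S^3$, the members of a tight pair are isotopic to $\xist$ and its mirror
image~\cite{elia92}. So $L$ gives rise to Legendrian realisations $L_+$ of $L$
and $L_-$ of $L^*$ in $(S^3,\xist)$. The linking numbers between different
components cancel in the sum of their Thurston--Bennequin invariants, hence
\[ \delta(L)=-\tb(L_+)-\tb(L_-).\]
Any two realisations $L_{\pm}$ arise in this way, as one sees by pulling back
the standard structures with suitable diffeomorphisms of~$S^3$. Since
stabilisation lowers $\tb$ by~$1$, Theorem~\ref{thm:DP} can be restated as
follows.

\begin{cor}
\label{cor:delta}
As $(\xi_+,\xi_-)$ ranges over the tight pairs on $S^3$ for which $L$ is
Legendrian, the values of $\delta(L)$ are precisely the integers greater than
or equal to~$\alpha(L)$.
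\end{cor}

\section{Contact solid tori}
\label{section:tori}
Let $V$ be an oriented solid torus with meridian $\mu$ and
longitude~$\lambda$, oriented such that the framing $\lambda+\mu$ differs from
$\lambda$ by one right-handed twist. If $V$ lies in~$S^3$, we take $\lambda$
to be the Seifert longitude. The {\bf slope} of the class $a\mu+b\lambda$
is~$a/b$; this is the reciprocal of the convention in~\cite{dige10}.

Suppose that $V$ carries a positive tight contact structure for which
$\partial V$ is convex. By tightness, the dividing curves are essential
and not meridional. We call their slope $s\in\Q$ the slope of~$V$. If there
are exactly two dividing curves, the classification by Giroux~\cite{giro00}
and Honda \cite[Theorem~2.3, Prop.~5.1]{hond00} gives the following.

\begin{itemize}
\item[(i)] If $s\in\Z$, then $V$ is a standard neighbourhood of a Legendrian
core with contact framing $\lambda+s\mu$, and it is universally tight. After a
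small perturbation of its boundary, $V$ is contactomorphic to
\[ M_R=\{ y^2+z^2\leq R^2\}\subset\bigl(J^1(S^1),\ker(dz-y\,dx)\bigr),\]
by a map that sends $\lambda+s\mu$ to the contact framing of the zero section.
\item[(ii)] If $s\notin\Z$, then $V$ is the union of a solid torus as in~(i),
of slope~$\lfloor s\rfloor$, and a sequence of basic slices. Their boundary
slopes increase from $\lfloor s\rfloor$ to $s$ along a shortest path in the
Farey graph. Each basic slice has a sign. If these signs all agree, then $V$
is universally tight.
\end{itemize}

The map in (i) is the unwinding used in \cite[Section~4]{dige10}. There, the
surplus dividing curves were removed by enlarging the solid torus inside~$S^3$.
That is not always possible for a knotted solid torus, but an abstract
enlargement is all we need. The next lemma is an instance of Honda's template
attaching~\cite{hond01}.

\begin{lem}
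\label{lem:two}
Let $(V,\xi)$ be a tight solid torus with convex boundary of slope~$s$. There
is a concentric solid torus $V_0\subset V$ whose boundary is convex with two
dividing curves of slope~$s$. Moreover, $\xi$ extends over a collar attached
to $\partial V$ in such a way that the enlarged solid torus is contactomorphic
to $V_0$ with an invariant collar attached.
\end{lem}

\begin{proof}
If $\partial V$ has more than two dividing curves, a convex meridional disc
with Legendrian boundary has a boundary parallel dividing arc. The
corresponding bypass lowers the number of dividing curves by two and does not
change their slope. Repeating this step, we arrive at~$V_0$.

The thickened torus $V\setminus\Int(V_0)$ is non-rotative, for otherwise it
would contain a convex torus of meridional slope. By
\cite[Lemma~5.7]{hond00}, such a layer is an $S^1$--invariant contact manifold
$A\times S^1$, where $A$ is an annulus and the $S^1$--factor has slope~$s$,
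and it is determined by the dividing set on~$A$. In our case this set consists
of two arcs that cross~$A$, and of arcs with both ends on the outer boundary.

If there are arcs of the second kind, one of them has neighbouring endpoints
$x_1,x_2$. The next endpoint $x_3$ belongs to a different arc. Attach a collar
to the outer boundary of~$A$, join $x_2$ to $x_3$ inside this collar, and
prolong all other arcs across it. No closed curve is formed, and the number of
arcs drops by one. After finitely many steps only the two crossing arcs are
left. Extend $\xi$ as an $S^1$--invariant contact structure with this dividing
set. By the classification just quoted, the enlarged layer is contactomorphic
to an invariant collar of~$\partial V_0$.
\end{proof}

Thus, $V$ is universally tight whenever $V_0$ is. If $s\in\Z$, then
Lemma~\ref{lem:two} and (i) embed $V$ in $J^1(S^1)$. The contactomorphisms
$(x,y,z)\mapsto(x,\varepsilon y,\varepsilon z)$ shrink the image into any given
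neighbourhood of the zero section. With the neighbourhood theorem for
Legendrian knots we obtain the following.

\begin{cor}
\label{cor:embed}
Let $V$ be a tight solid torus with convex boundary of slope $s\in\Z$, and let
$J$ be a Legendrian knot in $(S^3,\xist)$. There is a contact embedding of $V$
as a concentric solid torus in a tubular neighbourhood of $J$ that takes
$\lambda+s\mu$ to the contact framing of~$J$.
\end{cor}

Now let $V\subset(S^3,\xist)$ be a solid torus with core $K$ and convex
boundary of slope~$s$. The supremum $w(K)$ of all such slopes is the
{\bf contact width} of~$K$, introduced by Etnyre and Honda~\cite{etho05}. By
Lemma~\ref{lem:two}, (i) and~(ii), $V$ contains a Legendrian realisation of $K$
with $\tb=\lfloor s\rfloor$. So
\begin{equation}
\label{eqn:slope}
s\leq w(K)\;\;\;\mbox{and}\;\;\; s<\otb(K)+1.
\end{equation}

A solid torus in $(S^3,\xist)$ need not be universally tight, as
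McCullough~\cite{mccu23} has shown with the help of examples due to
Yasui~\cite{yasu16}. However, this can only happen for very special cores.

\begin{prop}
\label{prop:ut}
Let $V\subset(S^3,\xist)$ be a solid torus with core $K$ and convex boundary.
If $V$ is not universally tight, then $K$ is smoothly slice and $\otb(K)=-1$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:two} we may suppose that $\partial V$ has two dividing
curves. Then the slope $s$ is not an integer, and two consecutive basic slices
in (ii) have opposite signs. The convex torus $T$ between two such slices is
called {\bf mixed}. Its slope $s_0$ satisfies $\lfloor s\rfloor<s_0<s$, so
$s_0\notin\Z$. We apply the main theorem of~\cite{chme18}, of which we only
need the topological part.

\begin{thm}[Christian--Menke]
\label{thm:CM}
Let $W$ be an exact symplectic filling of a closed contact $3$--manifold~$M$,
and let $T\subset M$ be a mixed torus. There is a simple closed curve
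$\gamma\subset T$, meeting each dividing curve once, with the following
property. Let $M'$ be obtained by cutting $M$ along $T$ and gluing in two solid
tori with meridian~$\gamma$. Then $W$ is obtained from a possibly disconnected
filling of $M'$ by attaching a round $1$--handle $S^1\times D^1\times D^2$
along these two solid tori.
\end{thm}

Take $W$ to be the standard ball~$B^4$. The cocore $S^1\times\{0\}\times D^2$
of the round handle is a smooth solid torus in $B^4$ with boundary $T$ and
meridian~$\gamma$. Two parallel copies of $\gamma$ on $T$ therefore bound
disjoint discs in~$B^4$, and so their linking number in $S^3$ is zero. If
$\gamma$ has class $a\mu+b\lambda$, that linking number equals~$\pm ab$. Hence
$\gamma$ is isotopic to $\mu$ or to~$\lambda$.

A curve that meets $\mu$ once has integral slope. Since $s_0\notin\Z$, we
conclude that $\gamma$ is isotopic to~$\lambda$. This curve has the knot type
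of $K$ and bounds a smooth disc in~$B^4$, so $K$ is slice. Rudolph's
inequality~\cite{rudo95} then gives $\otb(K)\leq -1$.

The dividing curves of $T$ meet $\lambda$ once, which means that $s_0=\pm 1/k$
for some integer $k\geq 2$. In particular $s_0>-1$. Applying
(\ref{eqn:slope}) to the solid torus bounded by~$T$, we find $\otb(K)\geq -1$.
\end{proof}

Everything in this section has a mirror version for negative contact
structures. Reflection replaces the core $K$ by $K^*$ and the slope $s$
by~$-s$.

\section{Links in a solid torus}
\label{section:solid}
The following estimate is the central step of the paper. It does not refer to
an embedding of the solid torus in~$S^3$.

\begin{prop}
\label{prop:gap}
Let $(\xi_+,\xi_-)$ be a pair of universally tight contact structures, positive
and negative, on a solid torus~$V$. Suppose that $\partial V$ is convex for
both, with slopes $s_+<s_-$. If a link $L\subset\Int(V)$ of wrapping number $m$
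is Legendrian for both structures, then
\[ \delta(L)\geq m(s_--s_+).\]
\end{prop}

For the proof we have to know how the wrapping number behaves under coverings.

\begin{lem}
\label{lem:cover}
Let $\pi\co\widetilde{V}\rightarrow V$ be a connected finite covering of a
solid torus. For any link $L\subset\Int(V)$, the wrapping number of
$\widetilde{L}=\pi^{-1}(L)$ equals that of~$L$.
\end{lem}

\begin{proof}
Let $F$ be a meridional disc of $V$ that realises the wrapping number $m$
of~$L$, and put $\widetilde{F}=\pi^{-1}(F)$. The components of $\widetilde{F}$
show that the wrapping number of $\widetilde{L}$ is at most~$m$.

Choose a meridional disc $D$ of $\widetilde{V}$ that realises the wrapping
number of~$\widetilde{L}$. We may take it in general position, with
$\partial D$ disjoint from~$\widetilde{F}$. Among such discs, choose one for
which $D\cap\widetilde{F}$ has the fewest circles. Each of these circles
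$\gamma$ bounds discs $D_{\gamma}\subset D$ and
$F_{\gamma}\subset\widetilde{F}$. We write $|\cdot|$ for the number of points
in which a disc meets~$\widetilde{L}$.

If $D_{\gamma}$ is innermost, then $\pi$ embeds it in $V$ with interior
disjoint from~$F$. Exchanging $\pi(F_{\gamma})$ for $\pi(D_{\gamma})$ turns $F$
into another meridional disc, so $|D_{\gamma}|\geq|F_{\gamma}|$ by the choice
of~$F$.

Suppose that $D\cap\widetilde{F}$ is not empty. Pick a circle $\gamma_0$ for
which $|F_{\gamma_0}|$ is least. Passing to a subdisc, we may assume that
$F_{\gamma_0}$ is innermost. The disc $D_{\gamma_0}$ contains an innermost
disc~$D_{\gamma}$, and
\[ |D_{\gamma_0}|\geq|D_{\gamma}|\geq|F_{\gamma}|\geq|F_{\gamma_0}|.\]
If we replace $D_{\gamma_0}$ by a parallel copy of~$F_{\gamma_0}$, we get an
embedded meridional disc with no more points on $\widetilde{L}$ and fewer
circles on~$\widetilde{F}$. This contradicts the choice of~$D$.

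So $D$ is disjoint from~$\widetilde{F}$. Then $\pi$ embeds it as a meridional
disc of~$V$, whence $|D|\geq m$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
Put $\Delta=s_--s_+$. We first prove a slightly weaker estimate for integral
slopes, and then remove the error term.

\vspace{2mm}

{\bf Case 1: \boldmath{$s_{\pm}\in\Z$} and \boldmath{$\Delta\geq 5$}.}
We claim that
\begin{equation}
\label{eqn:weak}
\delta(L)\geq m(\Delta-2).
\end{equation}
Let $p\geq 2$ be the integer with $2p+1\leq\Delta\leq 2p+2$, and let $J$ be the
$(p,p+1)$--torus knot. It has a grid diagram of size $2p+1$, and its bridge
number is~$p$, see~\cite{schu54}. By Corollary~\ref{cor:delta} there is a tight
pair $(\eta_+,\eta_-)$ on $S^3$ for which $J$ is Legendrian with
$\delta(J)=\Delta$.

Corollary~\ref{cor:embed} and its mirror version provide orientation preserving
contact embeddings
\[ j_{\pm}\co(V,\xi_{\pm})\longrightarrow(S^3,\eta_{\pm})\]
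with cores isotopic to~$J$, such that $j_{\pm}$ takes $\lambda+s_{\pm}\mu$ to
the $\eta_{\pm}$--framing of~$J$. The two longitudes $\lambda+s_{\pm}\mu$
differ by $\Delta$ twists, and so do the two framings of~$J$. Hence $j_+$ and
$j_-$ take $\lambda$ to the same framing of~$J$. Torus knots are invertible, so
the two cores are isotopic as oriented knots. It follows that $j_+$ and $j_-$
are smoothly isotopic, and there is an orientation preserving diffeomorphism
$g$ of $S^3$ with $g\circ j_+=j_-$.

Now $(\eta_+,g^*\eta_-)$ is a tight pair on $S^3$ that pulls back to
$(\xi_+,\xi_-)$ under~$j_+$. The link $L'=j_+(L)$ is Legendrian for this pair,
with $\delta(L')=\delta(L)$, and it has wrapping number $m$ in a solid torus
with core~$J$. By Corollary~\ref{cor:delta}, inequality~(\ref{eqn:bridge}) and
Theorem~\ref{thm:Schubert} (whose inequality is trivial for $m=0$),
\[ \delta(L)\geq\alpha(L')\geq 2b(L')\geq 2mp\geq m(\Delta-2).\]

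\vspace{2mm}

{\bf Case 2: arbitrary slopes.}
Let $k$ be a positive integer with $ks_{\pm}\in\Z$ and $k\Delta\geq 5$. Pass to
the connected $k$--fold covering of~$V$, with the preimage of $\lambda$ as
longitude. The lifted contact structures are tight, because $\xi_{\pm}$ are
universally tight. The boundary is convex for both, with slopes~$ks_{\pm}$. The
preimage of $L$ has $\delta=k\,\delta(L)$, and wrapping number $m$ by
Lemma~\ref{lem:cover}. So (\ref{eqn:weak}) gives
\[ k\,\delta(L)\geq m(k\Delta-2).\]
Divide by~$k$, and let $k$ tend to infinity.
\end{proof}

\section{Satellite links in $S^3$}
\label{section:satellite}
We call a knot $K$ {\bf exceptional} if it is smoothly slice and at least one
of $\otb(K)$ and $\otb(K^*)$ equals~$-1$. The unknot and the knot $9_{46}$ are
examples. A knot of non-zero signature, for instance, is not exceptional.

\begin{thm}
\label{thm:arc}
Let $L$ be a satellite link with wrapping number $m$ whose companion $K$ is not
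exceptional. Then
\[ \alpha(L)\geq -m\bigl(w(K)+w(K^*)\bigr)
\;\;\;\mbox{and}\;\;\;
\alpha(L)>m\bigl(\alpha(K)-2\bigr).\]
\end{thm}

\begin{proof}
Let $V\supset L$ be the solid torus with core~$K$. By
Corollary~\ref{cor:delta} there is a tight pair $(\xi_+,\xi_-)$ on $S^3$ for
which $L$ is Legendrian with $\delta(L)=\alpha(L)$. After changing each of
$\xi_{\pm}$ by a small isotopy supported near~$\partial V$, we may assume that
$\partial V$ is convex for both. Let $s_{\pm}$ be the two slopes. From
(\ref{eqn:slope}) and its mirror version we have
\[ s_+\leq w(K),\;\;\; s_+<\otb(K)+1,\;\;\;
-s_-\leq w(K^*),\;\;\; -s_-<\otb(K^*)+1.\]
Together with Theorem~\ref{thm:DP}, applied to~$K$, this yields
\[ s_--s_+\geq -w(K)-w(K^*)
\;\;\;\mbox{and}\;\;\;
s_--s_+>\alpha(K)-2>0.\]

Since $K$ is not exceptional, Proposition~\ref{prop:ut} and its mirror version
show that both $\xi_+$ and $\xi_-$ restrict to universally tight contact
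structures on~$V$. By Proposition~\ref{prop:gap},
\[ \alpha(L)=\delta(L)\geq m(s_--s_+),\]
and both claims follow.
\end{proof}

\begin{rem}
Replace each segment in a minimal grid diagram of $K$ by $m$ parallel ones. The
result is a grid diagram of size $m\,\alpha(K)$ for a satellite of wrapping
number~$m$. So, for $K$ not exceptional, the least arc index of such a
satellite lies in the interval $(m\,\alpha(K)-2m,\,m\,\alpha(K)]$. If
$w(K)=\otb(K)$ and $w(K^*)=\otb(K^*)$, it equals $m\,\alpha(K)$, in exact
analogy with Theorem~\ref{thm:Schubert}.

For an exceptional companion, our proof fails at one point only. One of the two
contact structures on $V$ may become overtwisted in a covering, and then it
cannot be unwound.
\end{rem}

\section{Satellites of alternating knots}
\label{section:crossing}
To pass from the arc index to the crossing number, we use the following known
facts about knots.

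\begin{itemize}
\item[(a)] $\alpha(L)\leq c(L)+2$ for every knot $L$ (Bae and
Park~\cite{bapa00}).
\item[(b)] $\alpha(L)\leq c(L)$ if $L$ is prime and not alternating (Jin and
Park~\cite{jipa10}).
\item[(c)] $\alpha(K)=c(K)+2$ if $K$ is alternating (by (a) and the work of
Morton and Beltrami~\cite{mobe98} and Thistlethwaite~\cite{this88}).
\item[(d)] $\alpha(L_1\# L_2)=\alpha(L_1)+\alpha(L_2)-2$
(Cromwell~\cite{crom95}).
\end{itemize}

\begin{thm}
\label{thm:crossing}
Let $L$ be a proper satellite knot with wrapping number $m$ whose companion $K$
is not exceptional. Then $c(L)>m\bigl(\alpha(K)-2\bigr)$.
\end{thm}

\begin{proof}
If $L=L_1\# L_2$ with $L_2$ non-trivial, then (a), (d) and $\alpha(L_2)\geq 5$
give
\begin{equation}
\label{eqn:sum}
c(L)\geq\alpha(L_1)+\alpha(L_2)-4>\alpha(L_1).
\end{equation}
As before, $V$ denotes the solid torus with core~$K$. Its boundary is
incompressible in $S^3\setminus L$, because $K$ is non-trivial and $m\geq 1$.

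\vspace{2mm}

{\bf Case 1: \boldmath{$m=1$}.}
Here $L$ is the connected sum of $K$ with another knot, which is non-trivial
since the satellite is proper. So the claim follows from~(\ref{eqn:sum}).

\vspace{2mm}

{\bf Case 2: \boldmath{$m\geq 2$} and \boldmath{$L$} is prime.}
The torus $\partial V$ is essential in the exterior of~$L$. By Menasco's
theorem~\cite{mena84}, the exterior of a prime alternating knot contains no
essential torus, so $L$ is not alternating. Now (b) and Theorem~\ref{thm:arc}
give $c(L)\geq\alpha(L)>m(\alpha(K)-2)$.

\vspace{2mm}

{\bf Case 3: \boldmath{$m\geq 2$} and \boldmath{$L$} is composite.}
Let $S$ be a sphere that splits $L$ into two non-trivial summands, chosen
transverse to $\partial V$ and with the least number of circles of
intersection. Since $\partial V$ is incompressible and $S^3\setminus L$ is
irreducible, none of these circles bounds a disc in $S\setminus L$. Each of
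them is therefore parallel on $S\setminus L$ to a meridian of~$L$. It links
$L$ once, and so it is essential on~$\partial V$. An innermost circle on $S$
would bound a meridional disc of $V$ that meets $L$ in a single point, contrary
to $m\geq 2$. Hence $S$ is disjoint from~$\partial V$.

It follows that $S$ lies in $V$ and bounds a ball $B\subset V$, which meets $L$
in a knotted arc. Replace this arc by an unknotted one, and call the resulting
knot~$L_1$. Then $L=L_1\# L_2$ with $L_2$ non-trivial. Any meridional disc of
$V$ can be moved off $B$ by an isotopy that preserves~$L_1$, after which it
meets $L$ and $L_1$ in the same points. So $L_1$ has wrapping number at
least~$m$. By (\ref{eqn:sum}) and Theorem~\ref{thm:arc},
$c(L)>\alpha(L_1)>m(\alpha(K)-2)$.
\end{proof}

\begin{cor}
\label{cor:alternating}
Let $L$ be a proper satellite knot with wrapping number $m$ whose companion $K$
is alternating. Then $c(L)>m\,c(K)$. In particular, $L$ has more crossings than
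its companion.
\end{cor}

\begin{proof}
In view of Theorem~\ref{thm:crossing} and~(c), it suffices to show that a
non-trivial alternating knot is not exceptional. According to Ng~\cite{ng05},
an alternating knot satisfies
\[ \otb(K)=\sigma(K)-c_-(K)-1.\]
Here $c_-(K)$ is the number of negative crossings in a reduced alternating
diagram, and $\sigma$ is the signature, normalised to be positive on the
right-handed trefoil. If $K$ is slice, then $\sigma(K)=0$. So $\otb(K)=-1$
would force $K$ to be a positive knot, but a non-trivial positive knot is not
slice~\cite{rudo99}. The same argument applies to~$K^*$.
\end{proof}

\begin{rem}
Theorem~\ref{thm:crossing} also applies to non-alternating companions. It gives
$c(L)>c(K)$ for all satellite knots of wrapping number $m\geq 2$ whenever $K$
is not exceptional and $c(K)\leq 2\alpha(K)-4$.
\end{rem}

\begin{thebibliography}{99}
\bibitem{bapa00}
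{\sc Y. Bae and C.-Y. Park},
An upper bound of arc index of links,
{\it Math. Proc. Cambridge Philos. Soc.} {\bf 129} (2000), 491--500.

\bibitem{bime94}
{\sc J. S. Birman and W. W. Menasco},
Special positions for essential tori in link complements,
{\it Topology} {\bf 33} (1994), 525--556.

\bibitem{chme18}
{\sc A. Christian and M. Menke},
A JSJ-type decomposition theorem for symplectic fillings,
arXiv:1807.03420.

\bibitem{crom95}
{\sc P. R. Cromwell},
Embedding knots and links in an open book I: Basic properties,
{\it Topology Appl.} {\bf 64} (1995), 37--58.

\bibitem{dige10}
{\sc F. Ding and H. Geiges},
Legendrian helix and cable links,
{\it Commun. Contemp. Math.} {\bf 12} (2010), 487--500.

\bibitem{dypr13}
{\sc I. Dynnikov and M. Prasolov},
Bypasses for rectangular diagrams. A proof of the Jones conjecture and related
questions,
{\it Trans. Moscow Math. Soc.} {\bf 74} (2013), 97--144.

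\bibitem{elia92}
{\sc Ya. Eliashberg},
Contact $3$--manifolds twenty years since J. Martinet's work,
{\it Ann. Inst. Fourier (Grenoble)} {\bf 42} (1992), 165--192.

\bibitem{etho05}
{\sc J. B. Etnyre and K. Honda},
Cabling and transverse simplicity,
{\it Ann. of Math. (2)} {\bf 162} (2005), 1305--1333.

\bibitem{etve18}
{\sc J. B. Etnyre and V. V\'ertesi},
Legendrian satellites,
{\it Int. Math. Res. Not.} (2018), 7241--7304.

\bibitem{frhe91}
{\sc M. H. Freedman and Z.-X. He},
Divergence-free fields: energy and asymptotic crossing number,
{\it Ann. of Math. (2)} {\bf 134} (1991), 189--229.

\bibitem{giro00}
{\sc E. Giroux},
Structures de contact en dimension trois et bifurcations des feuilletages de
surfaces,
{\it Invent. Math.} {\bf 141} (2000), 615--689.

\bibitem{hond00}
{\sc K. Honda},
On the classification of tight contact structures~I,
{\it Geom. Topol.} {\bf 4} (2000), 309--368.

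\bibitem{hond01}
{\sc K. Honda},
Factoring nonrotative $T^2\times I$ layers,
{\it Geom. Topol.} {\bf 5} (2001), 925--938.

\bibitem{ito22}
{\sc T. Ito},
A quantitative Birman--Menasco finiteness theorem and its application to
crossing number,
{\it J. Topol.} {\bf 15} (2022), 1794--1806.

\bibitem{jipa10}
{\sc G. T. Jin and W. K. Park},
Prime knots with arc index up to $11$ and an upper bound of arc index for
non-alternating knots,
{\it J. Knot Theory Ramifications} {\bf 19} (2010), 1655--1672.

\bibitem{kale23}
{\sc E. Kalfagianni and C. R. S. Lee},
Jones diameter and crossing number of knots,
{\it Adv. Math.} {\bf 417} (2023), 108937.

\bibitem{kaza11}
{\sc A. Kazantsev},
The problem of detecting the satellite structure of a link by monotonic
simplification,
{\it J. Knot Theory Ramifications} {\bf 20} (2011), 109--125.

\bibitem{kirb97}
{\sc R. Kirby} (ed.),
Problems in low-dimensional topology,
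in: {\it Geometric Topology} (Athens, GA, 1993),
AMS/IP Stud. Adv. Math. {\bf 2.2}, Amer. Math. Soc. (1997), 35--473.

\bibitem{lack14}
{\sc M. Lackenby},
The crossing number of satellite knots,
{\it Algebr. Geom. Topol.} {\bf 14} (2014), 2379--2409.

\bibitem{leta16}
{\sc H. J. Lee and H. Takioka},
On the arc index of cable links and Whitehead doubles,
{\it J. Knot Theory Ramifications} {\bf 25} (2016), 1650041.

\bibitem{mats06}
{\sc H. Matsuda},
Links in an open book decomposition and in the standard contact structure,
{\it Proc. Amer. Math. Soc.} {\bf 134} (2006), 3697--3702.

\bibitem{mccu23}
{\sc A. McCullough},
Legendrian large cables and new phenomenon for nonuniformly thick knots,
{\it Algebr. Geom. Topol.} {\bf 23} (2023), 2561--2591.

\bibitem{mena84}
{\sc W. Menasco},
Closed incompressible surfaces in alternating knot and link complements,
{\it Topology} {\bf 23} (1984), 37--44.

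\bibitem{mobe98}
{\sc H. R. Morton and E. Beltrami},
Arc index and the Kauffman polynomial,
{\it Math. Proc. Cambridge Philos. Soc.} {\bf 123} (1998), 41--48.

\bibitem{ng05}
{\sc L. Ng},
A Legendrian Thurston--Bennequin bound from Khovanov homology,
{\it Algebr. Geom. Topol.} {\bf 5} (2005), 1637--1653.

\bibitem{nutt99}
{\sc I. J. Nutt},
Embedding knots and links in an open book III. On the braid index of satellite
links,
{\it Math. Proc. Cambridge Philos. Soc.} {\bf 126} (1999), 77--98.

\bibitem{rudo95}
{\sc L. Rudolph},
An obstruction to sliceness via contact geometry and ``classical'' gauge
theory,
{\it Invent. Math.} {\bf 119} (1995), 155--163.

\bibitem{rudo99}
{\sc L. Rudolph},
Positive links are strongly quasipositive,
{\it Geom. Topol. Monogr.} {\bf 2} (1999), 555--562.

\bibitem{schu54}
{\sc H. Schubert},
\"Uber eine numerische Knoteninvariante,
{\it Math. Z.} {\bf 61} (1954), 245--288.

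\bibitem{schu03}
{\sc J. Schultens},
Additivity of bridge numbers of knots,
{\it Math. Proc. Cambridge Philos. Soc.} {\bf 135} (2003), 539--544.

\bibitem{stoi11}
{\sc A. Stoimenow},
On the satellite crossing number conjecture,
{\it J. Topol. Anal.} {\bf 3} (2011), 109--143.

\bibitem{this88}
{\sc M. B. Thistlethwaite},
Kauffman's polynomial and alternating links,
{\it Topology} {\bf 27} (1988), 311--318.

\bibitem{yasu16}
{\sc K. Yasui},
Maximal Thurston--Bennequin number and reducible Legendrian surgery,
{\it Compos. Math.} {\bf 152} (2016), 1899--1914.
\end{thebibliography}

\end{document}
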